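\documentclass[10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\SH}{\mathrm{SH}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
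\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{The nearby cycles of valuation rings and perfectoid rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We compute the nearby cycles of the motivic sphere spectrum along any element of
any commutative ring, with no primes inverted, as the logarithmic cohomology of
the associated adic space. For a valuation ring they are given by the graded
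residue field, and for a perfectoid ring they are unchanged by tilting. This
extends a theorem of Nizio\l\ and Antieau--Mathew--Morrow from $p$-adic
$\K$-theory to stable cohomotopy, algebraic cobordism and every other cellular
theory, and determines what happens with integral coefficients.
\end{abstract}

\section{Introduction}

This paper is about how the cohomology of a ring changes when an element is
inverted. The prototype for our results is the following.

\begin{theorem}[{Antieau--Mathew--Morrow \cite[Thm.~1.4(1)]{AMM}, after Nizio\l\ \cite{Niz}}]
\label{thm:AMM}
If $R$ is smooth over a perfectoid valuation ring $\cO$ of mixed characteristic,
then $\K(R;\FF_p)\simeq\K(R[1/p];\FF_p)$.
\end{theorem}

In the proof, d\'evissage replaces $\K$-theory with supports by the
$\mathrm{G}$-theory of $R/p$. One can then pass to the tilt of $\cO$, where
Temkin's inseparable local uniformization applies. Bouis and Kundu
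\cite[Cor.~D]{BK} proved the analog for motivic cohomology by means of syntomic
cohomology. A general cohomology theory has neither d\'evissage nor a syntomic
description. We will see that Theorem~\ref{thm:AMM} nevertheless comes from an
integral statement about the sphere spectrum, valid over every valuation ring.

Call a motivic spectrum \emph{lisse} if it lies in the localizing subcategory
generated by the dualizable objects. All cellular spectra are lisse; examples are
the sphere $\one$, algebraic cobordism $\MGL$, and the spectrum $\KGL$
representing $\KH$. For a valued field $L$ with value group $\Gamma$ and residue
field $\kappa$, put $\gr L=\bigoplus_{\gamma\in\Gamma}L_{\geq\gamma}/L_{>\gamma}$.
Its spectrum is a torsor under the $\kappa$-protorus with character group $\Gamma$.

\begin{theorem}[Theorem~\ref{thm:val} and Corollary~\ref{cor:pdiv}]
\label{thm:introval}
Let $V$ be any valuation ring, with fraction field $L$ and residue field
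$\kappa$. Let $X$ be a smooth $V$-scheme and let $E\in\SH(V)$ be lisse.
\begin{enumerate}
\item The pushforward of $\one$ along $\Spec L\to\Spec V$ restricts, at the closed
point, to the pushforward of $\one$ along $\Spec\gr L\to\Spec\kappa$. If $V$ has
rank one, there is consequently a cartesian square
\[\begin{CD} E(X) @>>> E(X_L)\\ @VVV @VVV\\ E(X_\kappa) @>>> E(X_{\gr L}).\end{CD}\]
\item Suppose that the value group is $p$-divisible, and that either $p=0$ in $V$
or $L=V[1/p]$. Then $E(X)/p\to E(X_L)/p$ is an equivalence.
\end{enumerate}
\end{theorem}

Nothing is assumed about the residue field or the defect. Since $\K=\KH$ on smooth
algebras over valuation rings \cite[Cor.~2.3, Prop.~2.4]{AMM}, part (2) contains
Theorem~\ref{thm:AMM}, and shows that only the value group of $\cO$ matters there.
The role of tilting is explained by our second result, which holds for all
perfectoid rings. We write $E(X\text{ on }t)$ for the fiber of
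$E(X)\to E(X[1/t])$.

\begin{theorem}[Theorem~\ref{thm:tilt}]
\label{thm:introtilt}
Let $A$ be a perfectoid ring, and let $\varpi^\flat\in A^\flat$ be such that
$\varpi=(\varpi^\flat)^\sharp$ is a unit multiple of $p$. The nearby cycles of the
sphere spectrum for $(A,\varpi)$ and for $(A^\flat,\varpi^\flat)$ are equivalent
as commutative algebras in $\SH(A/\varpi)$. Hence, if $X$ and $X^\flat$ are smooth
schemes over $A$ and $A^\flat$ with the same reduction, then
\[E(X\text{ on }\varpi)\simeq E(X^\flat\text{ on }\varpi^\flat)\]
for every lisse $E\in\SH(\ZZ)$.
\end{theorem}

Both theorems are instances of one formula. For a ring $A$ and $t\in A$, let
$\Spa(A)$ be the space of $t$-adically continuous valuations on $A[1/t]$ which are
bounded by $1$ on $A$. The leading terms of functions form a sheaf of graded rings
on it. From the leading terms alone we build a cohomology theory $H$, whose stalk
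at a rank one point is the cohomology of the graded residue field
(Construction~\ref{con:H}).

\begin{theorem}[Corollary~\ref{cor:main}]
\label{thm:intromain}
Let $A$ be any ring, let $t\in A$, and let $i$ and $j$ be the inclusions of
$\Spec A/t$ and $\Spec A[1/t]$ in $\Spec A$. There is a natural equivalence
\[i^*j_*\one\simeq H(\Spa(A))\]
of commutative algebras in $\SH(A/t)$.
\end{theorem}

Results of this kind were known away from the residue characteristic. Ayoub
\cite{Ayo15} treated discretely valued fields of residue characteristic zero.
With rational coefficients and \'etale descent, Vezzani \cite{Vez} proved a tilting
equivalence for all rigid analytic motives, and Ayoub--Gallauer--Vezzani \cite{AGV}
described the nearby cycles of the unit. Jin recently proved absolute purity for
the sphere on regular schemes after inverting the residue characteristics (see the
account in \cite[\S2.2]{CD}). At the residue characteristic, the nearby cycles of
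motivic cohomology were studied by Frankland--Spitzweck \cite{FS} and
Annala--Elmanto \cite{AE}. Their aim was the motivic Steenrod algebra, which has
since been determined by Bachmann--Hopkins \cite{BHop}, together with the
Hopkins--Morel isomorphism. Theorem~\ref{thm:introval} gives a second proof of that
isomorphism (Remark~\ref{rem:HM}). We use no alterations and no uniformization,
and in particular not the resolution of singularities announced this month (see
\cite[\S1]{CD}). Resolution would reduce Theorem~\ref{thm:intromain} to
D\'eglise's absolute purity conjecture for the integral sphere spectrum, which we
do not use either.

The proof has two parts. The first shows that $H$ satisfies smooth base change.
This comes down to the contractibility of a disc over an arbitrary valued field.
Such a disc may be wildly ramified, but its graded residue fields look like those
of a tree of affine lines, by the theory of MacLane and Vaqui\'e \cite{Mac,Vaq},
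which we use in the form of minimal pairs \cite{APZ}. Smooth base change makes $H$
into a motivic spectrum on the generic fiber. That spectrum receives a map from
the sphere, and the second part of the proof shows that this map is inverse to
the evident comparison map.

Several ideas are borrowed. Graded reduction is due to Temkin \cite{Tem04}, and
the principle that leading terms control valued geometry is that of
Hrushovski--Kazhdan \cite{HK}. Our logarithmic cohomology is modeled on
\cite{Ayo15,Park}, the analytification in Section~\ref{sec:nearby} on
\cite{Ayo15,AGV}, and the reduction to one-dimensional discs on Bartenwerfer's
vanishing theorem \cite{Bar}.

\subsection*{Notation}

Rings are commutative, schemes are qcqs, and valuations are written additively.
We write $\SH(X)$ for the stable motivic $\infty$-category. For $f\colon Y\to X$
and $E\in\SH(X)$ we put
\[E|_Y=f^*E,\qquad E(Y)=\map(\one,E|_Y),\qquad \one^Y=f_*\one.\]
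We freely use compact generation, smooth and proper base change, localization,
nil-invariance, homotopy purity, and continuity along cofiltered limits with
affine transition maps; see \cite{Ayo07} and \cite[App.~C]{Hoy14}. As $f_*$
preserves colimits, $f_*f^*E\simeq E\otimes f_*\one$ when $E$ is lisse. In that
case, for $X$ smooth over $A$, localization and smooth base change give
\begin{equation}\label{eq:support}
E(X\text{ on }t)\simeq\fib\big(E(X/t)\to(i^*E\otimes i^*j_*\one)(X/t)\big).
\end{equation}
On a spectral space of finite Krull dimension, equivalences of sheaves with values
in a compactly generated stable $\infty$-category are detected on stalks
\cite[Thm.~3.12]{CM}.

\section{Logarithmic cohomology}

This section collects the toric computations that we need. Given a diagram of
schemes $Y\xrightarrow{s}P\xleftarrow{u}T$, we can form the commutative algebra
$s^*u_*\one$ in $\SH(Y)$. It is contravariant in the diagram, and by continuity it
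takes filtered colimits of diagrams of rings to colimits.

\begin{definition}
A \emph{log structure} on $Y$ consists of
\begin{itemize}
\item an abelian group $\Gamma$ and a submonoid $Q$ generating it,
\item a $\Gamma$-graded quasi-coherent algebra $R^\circ$ with $R^\circ_0=\cO_Y$ and
$R^\circ_\gamma\otimes R^\circ_{\gamma'}\cong R^\circ_{\gamma+\gamma'}$ under
multiplication,
\item an $\cO_Y$-algebra map $s\colon R=\bigoplus_{q\in Q}R^\circ_q\to\cO_Y$.
\end{itemize}
Its \emph{log algebra} is $\cL=s^*u_*\one$, where $u$ is the map
$T=\Spec_YR^\circ\to\Spec_YR$. There is a natural map $\one^T\to\cL$. We call the
log structure \emph{ordered} if $Q$ is the positive cone of a total order on
$\Gamma$ and each $R^\circ_\gamma$ is free.
\end{definition}

\begin{example}\label{ex:snc}
Functions $f_1,\dots,f_r$ on $Y$ define a log structure with $Q=\NN^r$,
$R=\cO_Y[x_1,\dots,x_r]$ and $s(x_k)=f_k$. Denote its log algebra by
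$\cL(f_1,\dots,f_r)$. For $u\colon\Gm\to\Aff^1$, homotopy purity gives a cofiber
sequence
\[\one\to u_*\one\to 0_*\Sigma^{-1,-1}\one.\]
It also shows that, over any base, the pushforward of $\one$ along
$\Gm^r\to\Aff^r$ is the external product of $r$ copies of $u_*\one$. So
$\cL(f_1,\dots,f_r)=\bigotimes_k\cL(f_k)$ commutes with pullback, and
$\cL(0)=\one^{\Gm}=\one\oplus\Sigma^{-1,-1}\one$.
\end{example}

\begin{example}\label{ex:can}
Let $t$ be a nonzerodivisor on $Y$. The \emph{canonical} log structure has $Q=Q(Y)$
the monoid of invertible ideals containing a power of $t$. The group $\Gamma$
consists of the fractional ideals generated by $Q$, the algebra is
$R^\circ=\bigoplus_{\mathfrak a\in\Gamma}\mathfrak a$, and $s$ is given by the
inclusions. We write $\cL_Y$ for its log algebra. This is functorial for maps of
$t$-torsion-free schemes. Over $Y[1/t]$ the section $s$ factors through the
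pro-open immersion $u$, so $\cL_Y|_{Y[1/t]}=\one$.
\end{example}

\begin{lemma}\label{lem:ordered}
Consider an ordered log structure on an affine scheme $Y$.
\begin{enumerate}
\item The algebra $\cL$ is a filtered colimit of algebras $\cL(f_1,\dots,f_r)$.
The formation of $\cL$ and of $\one^T$ commutes with pullback.
\item If $s(R_q)=0$ for all $q\neq0$, then $\one^T\simeq\cL$.
\item Let $Y$ be local, and suppose given a map to our log structure from another
one, indexed by $(\Gamma_1,Q_1)$. Put $F=Q_1\cap\ker(\Gamma_1\to\Gamma)$. If
$\Gamma_1\to\Gamma$ is onto and the preimage of $Q$ is $Q_1-F$, then the two log
algebras agree.
\item Let $Y$ be the localization at $\xi=0$ of the affine line over a field, with
generic point $\eta$. Suppose that $Q$ has a least nonzero element $\epsilon$,
that $s(R_\epsilon)=(\xi)$, and that $s(R_q)=0$ for $q\notin\NN\epsilon$. Then
$\cL\simeq\eta_*\eta^*\cL$.
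\end{enumerate}
\end{lemma}

\begin{proof}
The positive cone of a totally ordered group is a filtered union of submonoids
isomorphic to $\NN^r$ \cite[Thm.~6.1.30]{GR}. So (1) and (2) follow from
Example~\ref{ex:snc}.

In (3), $s$ sends generators of the summands indexed by $F$ to units. Inverting
them, we may replace $Q_1$ by $Q_1-F$. We may then assume $Q=\NN^r$, so that
$Q_1=\ker(\Gamma_1\to\Gamma)\times\NN^r$. The first diagram is now
$Y\to\Aff^r_{Y'}\leftarrow\mathbb{G}^r_{m,Y'}$ for some $Y$-scheme $Y'$, and
Example~\ref{ex:snc} applies again.

In (4), $\epsilon$ is a basis vector of each $\NN^r\subset Q$ that contains it. So
$\cL$ is a filtered colimit of algebras
$\cL(\xi,0,\dots,0)=\eta_*\one\otimes(\one^{\Gm})^{\otimes(r-1)}$.
\end{proof}

\section{Riemann--Zariski spaces}

In this section we define a candidate $\Phi$ for $j_*\one$, first with models and
then with valuations.

Let $\cS$ be the category of separated $\ZZ[t]$-schemes of finite type on which $t$
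is a nonzerodivisor. It has fiber products, obtained from the usual ones by killing
the $t$-power torsion. A \emph{modification} of $X\in\cS$ is a proper map
$\pi\colon X'\to X$ in $\cS$ which is an isomorphism over $X[1/t]$. Modifications
are stable under base change in $\cS$ and have dimension at most $\dim X$. They
form a cofiltered poset, in which the blowups of ideals containing a power of $t$
are cofinal.

We recall the structure of $\RZ(X)=\lim X'$; see \cite[Ch.~0, \S8.7; Ch.~II,
\S3]{FK} or \cite{Tem11}. Let $z\in\RZ(X)$ be a point where $t$ vanishes, and put
$J_z=\bigcap_nt^n\cO_z$. Then $\cO_z[1/t]$ is a local ring with maximal ideal $J_z$,
and $W_z=\cO_z/J_z$ is a valuation ring with fraction field $L_z=W_z[1/t]$. In
particular the canonical log structure on $\cO_z$ is ordered, and its group is the
value group of $W_z$.

\begin{definition}
For $X\in\cS$, let $\Phi_X=\colim_{\pi\colon X'\to X}\pi_*\cL_{X'}$. For a
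$t$-torsion-free $\ZZ[t]$-algebra $A$, written as a filtered colimit of finitely
generated ones $A_\lambda$, let $\Phi_A=\colim\Phi_{A_\lambda}|_A$.
\end{definition}

The algebra $\Phi_X$ is contravariant in $X$, and $\Phi_X\simeq\pi_*\Phi_{X'}$ for
every modification. As $\Phi_X$ restricts to $\one$ on $X[1/t]$, there is a natural
map of commutative algebras
\[c\colon\Phi_X\to j_*\one.\]

\begin{lemma}\label{lem:points}
Let $(\pi_\alpha\colon X_\alpha\to X)$ be a cofiltered system of modifications, and
let $C_\alpha\in\SH(X_\alpha)$ be equipped with compatible transition maps. If
$\colim C_\alpha|_{k(x)}=0$ for every $x\in\lim X_\alpha$, then
$\colim\pi_{\alpha*}C_\alpha=0$.
\end{lemma}

\begin{proof}
Let $M\in\SH(X)$ be compact. Then
$U\mapsto\colim\map(M|_{U_\alpha},C_\alpha|_{U_\alpha})$ is a sheaf on the
finite-dimensional spectral space $\lim X_\alpha$. Its stalk at $x$ is the spectrum
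of maps from $M|_{\cO_x}$ to $\colim C_\alpha|_{\cO_x}$. The target is zero, because
over a finite-dimensional scheme the restrictions to residue fields are jointly
conservative \cite[Prop.~B.3]{BH}.
\end{proof}

\begin{lemma}\label{lem:stalk}
For $z\in\RZ(X)$ we have
$\colim_{X'}\Phi_{X'}|_{\cO_z}\simeq\colim_{X'}\cL_{X'}|_{\cO_z}\simeq\cL_{\cO_z}$.
Moreover, $\Phi$ commutes with restriction to open subschemes.
\end{lemma}

\begin{proof}
The first equivalence holds by cofinality. For the second we apply
Lemma~\ref{lem:ordered}(3) with $Q_1=\colim Q(X')$. A principal ideal of $\cO_z$
containing $t^n$ extends to a coherent ideal containing $t^n$ on some $X'$, and
this becomes invertible after a blowup. So $\Gamma_1\to\Gamma$ is onto. Next let
$\mathfrak a\in\Gamma_1$ satisfy $\mathfrak a\cO_z\subset\cO_z$. After a blowup,
$\mathfrak b=\mathfrak a+\cO$ is invertible. Then $\mathfrak a\mathfrak b^{-1}$ and
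$\mathfrak b^{-1}$ lie in $Q_1$, and the latter is trivial at $z$. This verifies
the remaining hypothesis.

If $U\subset X$ is open, the modifications $U\times_XX'$ of $U$ are cofinal, since
ideals extend. The last claim therefore follows from the first by
Lemma~\ref{lem:points}.
\end{proof}

We turn to valuations. For a $\ZZ[t]$-algebra $A$, let $\Spa(A)$ be the space of
valuations $w$ on $A[1/t]$ such that $w(A)\geq0$, $w(t)>0$, and the multiples of
$w(t)$ are cofinal in the value group. It is spectral, and the generizations of a
point are coarsenings, so they form a chain \cite{Hub}. If $\Spec A\in\cS$, then
$\Spa(A)$ is the locus $t=0$ in $\RZ(\Spec A)$.

\begin{construction}\label{con:H}
Let $S\subset\Spa(A)$ be pro-constructible. Let $\cO(S)$ be the localization of
$A[1/t]$ at the elements that have finite value at all points of $S$. Put
\[A_S=\{f\in\cO(S):w(f)\geq0\text{ on }S\},\qquad
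I_S=\{f\in\cO(S):w(f)>0\text{ on }S\},\]
and $\bar A_S=A_S/I_S$. The ring of leading terms
\[\gr(S)=\bigoplus_{\gamma\in\cO(S)^\times/A_S^\times}\gamma A_S/\gamma I_S\]
is a log structure on $\bar A_S$, where $Q$ consists of the classes of elements of
$A_S$ and $s$ is induced by the inclusions $\gamma A_S\subset A_S$.

Fix a ring $k$ over which $\bar A_S$ is an algebra, and let $\Lambda(S)\in\SH(k)$ be
the pushforward of the log algebra. We define $H(S)$ to be the global sections of
the sheafification of the presheaf $U\mapsto\Lambda(U)$ on quasi-compact opens of
$S$. There are natural maps of commutative algebras
\[\one^{\Spec\gr(S)}\to\Lambda(S)\to H(S).\]
\end{construction}

The second map is an equivalence if $S$ has a unique closed point. If $S=\{w\}$,
then $\gr(w)=\gr(S)$ is the graded ring of the valued field underlying $w$, its
degree zero part is the residue field $k(w)$, and both maps are equivalences by
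Lemma~\ref{lem:ordered}(2).

The same recipe defines $H$ for any spectral space equipped with a presheaf of
diagrams of rings $B\leftarrow R\to R^\circ$, with $B$ a $k$-algebra. It is
contravariant in such spaces.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item $H$ depends only on the sheafification of the presheaf of diagrams.
\item $\Lambda$ and $H$ take cofiltered limits of pairs $(\Spec A,S)$ to colimits.
In particular, the stalk at $w$ of the sheaf defining $H(S)$ is $\Lambda(S_{(w)})$,
where $S_{(w)}$ is the set of generizations of $w$ in $S$.
\item If $S$ has finite dimension and is the union of closed subsets $S_1$ and
$S_2$, then $H(S)=H(S_1)\times_{H(S_1\cap S_2)}H(S_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functor $\Lambda$ on diagrams is left Kan extended from the finitely
presented diagrams $d$. So for a presheaf of diagrams $\mathcal D$, the presheaf
$\Lambda(\mathcal D)$ is a colimit of the presheaves
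$\mathrm{Hom}(d,\mathcal D)\otimes\Lambda(d)$. The sheafification of the presheaf of
sets $\mathrm{Hom}(d,\mathcal D)$ depends only on that of $\mathcal D$.

(2) A function which is finite on $S$ has value at most $nw(t)$ there, for some
$n$, and inequalities between values are constructible conditions. By compactness,
all the rings in Construction~\ref{con:H} commute with the limit. Cohomology of
spectral spaces does too.

(3) As $S_{(w)}$ is a chain, it lies in $S_1$ or in $S_2$. So the square is
cartesian on stalks.
\end{proof}

\begin{proposition}\label{prop:valuative}
Let $A$ be $t$-torsion-free, let $I\subset A$ be an ideal containing $t$, and let
$S=\{w\in\Spa(A):w(I)>0\}$. There is a natural equivalence
$\Phi_A|_{A/I}\simeq H(S)$.
\end{proposition}

\begin{proof}
Both sides commute with filtered colimits, so we may assume $X=\Spec A\in\cS$. For
a modification $X'$, give the closed subscheme $X'_I$ cut out by $I$ the sheaf of
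diagrams $\cO_{X'_I}\leftarrow R\to R^\circ$ coming from the canonical log
structure of $X'$. Then $H(X'_I)$ is the pushforward of $\cL_{X'}|_{X'_I}$, as one
sees on stalks. By proper base change, $\Phi_A|_{A/I}=\colim H(X'_I)$.

The limit of the spaces $X'_I$ is $S$. Taking leading terms maps the limiting sheaf
of diagrams to the sheaf of Construction~\ref{con:H}. At $w\in S$, the stalk of the
resulting source sheaf is the pushforward of $\cL_{\cO_w}|_{\cO_w/I}$, by
Lemma~\ref{lem:stalk}. Now $\cO_w=A_{S_{(w)}}$, and the reduction of $\cO_w/I$ is
$\bar A_{S_{(w)}}$. So the map is an equivalence on stalks by nil-invariance and
Lemma~\ref{lem:ordered}(1).
\end{proof}

\section{Discs over valued fields}

In this section $W$ is a henselian valuation ring of arbitrary rank, with valuation
$v$, maximal ideal $\fm$ and residue field $\kappa$. Its fraction field is
$L=W[1/t]$ for some $t\in\fm$. Let $Z\subset\Spa(W[T])$ be the closed subset where
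$w(\fm)>0$. Its points are extensions of $v$ to $L[T]$, and $\dim Z\leq1$ by
Abhyankar's inequality. For $y\in\Aff^1_\kappa$, let $Z_y\subset Z$ be the set of
valuations with center $y$. Our goal is the following.

\begin{theorem}\label{thm:disc}
The natural map $\one^{\Spec(\gr L\otimes_\kappa k(y))}\to H(Z_y)$ is an equivalence
in $\SH(k(y))$.
\end{theorem}

Fix an algebraic closure $\bar L$, with valuation ring $\bar W$ and value group $G$,
and define $\bar Z$ accordingly. Restriction $q\colon\bar Z\to Z$ is onto, and its
fibers are the orbits of $\mathrm{Aut}(\bar L/L)$. We view $b\in\bar W$ as the point
$f\mapsto v(f(b))$. If $a\in\bar W$ and $r\geq0$ lies in an ordered group containing
$G$ as a cofinal subgroup, we also have the point
\[\textstyle w_{a,r}\colon\sum_nc_n(T-a)^n\mapsto\min_n(v(c_n)+nr).\]

For $r\in G_{\geq0}$, put $B(a,r)=\{w\in\bar Z:w(T-a)>r\}$. These sets are closed
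and constructible, and any two of them are nested or disjoint. A \emph{ball} is the
intersection of a nonempty chain of such sets. By compactness, balls are nonempty,
they are stable under intersections of chains, and $q$ commutes with these
intersections.

Let $\phi$ be the minimal polynomial of $a$ over $L$, and put
\[h(r)=\sum_{\phi(a')=0}\min(r,v(a-a')),\]
where roots are counted with multiplicity. This function is strictly increasing,
and it is a bijection of $G_{\geq0}$. Each $w\in Z$ has a lift $\bar w$ for which
$a$ maximizes $\bar w(T-a')$ among the roots $a'$. For this lift,
$w(\phi)=h(\bar w(T-a))$. It follows that
\begin{equation}\label{eq:h}
q(B(a,r))=\{w\in Z:w(\phi)>h(r)\}.
\end{equation}
In particular the image of a ball is closed.

If $b\in\bar L$ is not in $B(a,r)$, then $w((T-b)-(a-b))>v(a-b)$ on $B(a,r)$. So a
rational function $f$ with no zeros or poles in a ball $B$ has a \emph{constant
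leading term} there: for some $c_f\in\bar L^\times$, we have $w(f-c_f)>v(c_f)$ for
all $w\in B$. The leading terms of such $f\in L(T)$ are the nonzero homogeneous
elements of a graded subfield $\gr_B\subset\gr\bar L$, and $\gr_B$ maps to
$\gr(q(B))$. For a chain of balls, $\gr_{\bigcap B_\alpha}=\bigcup\gr_{B_\alpha}$.
We put
\[N(B)=\cofib\big(\one^{\Spec\gr_B}\to H(q(B))\big),\]
formed over any subfield of the degree zero part of $\gr_B$. We will show that
$N(B)=0$.

We first describe circles. A pair $(a,r)\in\bar W\times G_{\geq0}$ is
\emph{minimal} if $a$ has least degree over $L$ among the $b$ with $v(b-a)\geq r$.
Fix a minimal pair, and write
\[\kk=\gr L(a),\qquad\gamma=h(r),\qquad C=\{w\in Z:w(\phi)=\gamma\},\qquad
\mu=q(w_{a,r}).\]
A nonzero $f\in L[T]$ of degree less than $\deg\phi$ has the constant leading term
$f(a)$ on $\{w(T-a)\geq r\}$. This gives a map $\kk[\phi^{\pm1}]\to\gr(C)$, with
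$\phi$ of degree $\gamma$. Let $\kappa_a$ be the residue field of $L(a)$. The degree
zero part of $\kk[\phi^{\pm1}]$ is $\kappa_a[\xi^{\pm1}]$, where $\xi=\phi^e/g$,
the integer $e$ is the order of $\gamma$ modulo $v(L(a)^\times)$, and $g\in\kk$ is
nonzero of degree $e\gamma$. Taking centers gives a spectral map
\[\rho\colon C\to\Spec\kappa_a[\xi^{\pm1}].\]
The next lemma is essentially classical \cite{Mac,APZ}.

\begin{lemma}\label{lem:circle}
\begin{enumerate}
\item The generic fiber of $\rho$ is $\{\mu\}$, and
$\gr(\mu)=\kk[\phi^{\pm1}]\otimes_{\kappa_a[\xi^{\pm1}]}\kappa_a(\xi)$.
\item The fiber over a closed point $y$ is $q(B_y)$ for a ball $B_y=B(b,r)$ with
$v(b-a)=r$. It contains exactly one specialization $z_y$ of $\mu$, and
$\gr_{B_y}=\kk[\phi^{\pm1}]\otimes_{\kappa_a[\xi^{\pm1}]}k(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in C$, and choose a lift $\bar w$ as above, so that $\bar w(T-a)=r$. There are
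two cases. If $\bar w=w_{a,r}$, then the residue of $\xi$ is transcendental over
$\kappa_a$. Otherwise $\bar w$ lies in a ball $B(b,r)$ with $v(b-a)=r$, and this
ball contains no root of $\phi$. Then $\xi$ has constant, algebraic residue on it,
so its image lies in a single closed fiber of $\rho$.

Thus the generic fiber is $\{\mu\}$, and $\kk[\phi]\to\gr(\mu)$ is injective. Every
polynomial can be written $\sum f_n\phi^n$ with $\deg f_n<\deg\phi$, so its leading
term at $\mu$ lies in $\kk[\phi]$. This proves (1).

Since $k(\mu)=\kappa_a(\xi)$, there is exactly one specialization $z_y$ of $\mu$
over $y$, and $k(z_y)=k(y)$. Each $q(B(b,r))$ contains a specialization of $\mu$,
namely $q(w_{b,r+\epsilon})$ with $\epsilon$ a positive infinitesimal. So all these
sets in the fiber over $y$ contain $z_y$. The corresponding balls have the same
radius, so they are conjugate, and the fiber is the image of any one of them, $B_y$.

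Finally, $\kk[\phi^{\pm1}]\otimes k(y)\to\gr_{B_y}$ is a map of graded fields, so it
is injective. It is onto in degree zero, as that part of $\gr_{B_y}$ embeds in
$k(z_y)$. It is onto on degrees, because a function with constant leading term
$c_f$ on $B_y$ has value $v(c_f)$ at the generization $\mu$ of $z_y$.
\end{proof}

\begin{proposition}\label{prop:circle}
Restriction induces an equivalence
\[\cofib\big(\one^{\Spec\kk[\phi^{\pm1}]}\to H(C)\big)\simeq\bigoplus_yN(B_y),\]
where $y$ runs over the closed points of $\Spec\kappa_a[\xi^{\pm1}]$.
\end{proposition}

\begin{proof}
The scheme $P=\Spec\kk[\phi^{\pm1}]$ is a protorus torsor over the curve
$\Spec\kappa_a[\xi^{\pm1}]$. Consider the map of sheaves
$\one^{P_U}\to H(\rho^{-1}U)$ on this curve. It is an equivalence at the generic
point by Lemma~\ref{lem:circle}(1). The global sections of its cofiber are therefore
the sum of the stalks at the closed points.

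Let $\cO_y$ be the local ring of the curve at $y$. The stalk of the map at $y$ is
$\one^{P_{\cO_y}}\to H(q(B_y)\cup\{\mu\})$. By Lemma~\ref{lem:H}(3),
\[H(q(B_y)\cup\{\mu\})=\Lambda(\{\mu,z_y\})\times_{\Lambda(\{z_y\})}H(q(B_y)).\]
As $P_y=\Spec\gr_{B_y}$, it remains to see that the square
\[\begin{CD}\one^{P_{\cO_y}} @>>> \Lambda(\{\mu,z_y\})\\ @VVV @VVV\\
\one^{P_y} @>>> \Lambda(\{z_y\})\end{CD}\]
is cartesian. We have $\bar A_{\{\mu,z_y\}}=\cO_y$, and the top row is the
pushforward of a map $\one^{P_{\cO_y}}\to\cL$ in $\SH(\cO_y)$. By
Lemma~\ref{lem:ordered}(1), the bottom row is the pushforward of its restriction to
the closed point. At the generic point this map is an equivalence, by
Lemma~\ref{lem:ordered}(2),(3) and Lemma~\ref{lem:circle}(1). We conclude by
localization.
\end{proof}

\begin{proposition}\label{prop:ball}
For every ball $B$ we have $N(B)=0$.
\end{proposition}

\begin{proof}
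Suppose that $\alpha$ is a nonzero map from a compact object to $N(B)$. By
Lemma~\ref{lem:H}(2), $N$ takes intersections of chains to colimits. By Zorn's
lemma we may shrink $B$, keeping the base field fixed, until $\alpha$ vanishes on
every smaller ball.

If $B$ is a point $\bar w$, then $\gr_B=\gr(q(\bar w))$ and $N(B)=0$. So $B$ is not
a point. It then meets $\bar W$, since otherwise every nonzero polynomial would
have constant value on $B$. Choose $a\in B\cap\bar W$ of least degree, with minimal
polynomial $\phi$, and put $\kk=\gr L(a)$.

We have $B=\bigcap_{r\in\Delta}B(a,r)$ for a nonempty initial segment
$\Delta\subset G_{\geq0}$. This segment is proper, as $B\neq\{a\}$. Let
$\Sigma=G_{\geq0}\setminus h(\Delta)$ and $D=q(B)$. By \eqref{eq:h},
\[D=\{w\in Z:w(\phi)>h(\Delta)\}.\]
If $h(r)\in\Sigma$, then $(a,r)$ is a minimal pair and $B(a,r)\subsetneq B$. A
polynomial without zeros in $B$ or in $B(a,r)$ has the same value at $a$ as its
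remainder modulo $\phi$. Hence $\gr_B=\gr_{B(a,r)}=\kk$.

Suppose that $w\in D$ and that $w(\phi)$ is finite and not in $G$. Then the nonzero
terms of an expansion $\sum f_n\phi^n$, with $\deg f_n<\deg\phi$, have distinct
values. So $w$ is determined by the cut of $G$ defined by $w(\phi)$, and
$\gr(w)=\kk[\phi^{\pm1}]$. Using the points $w_{a,r}$, we obtain a unique
$z_-\in D$ with $h(\Delta)<z_-(\phi)<\Sigma$. For $\gamma\in\Sigma$ we likewise
obtain a unique $z_\gamma\in D$ with $z_\gamma(\phi)$ infinitesimally larger than
$\gamma$.

For a pro-constructible $S\subset D$ on which $\phi$ is finite, put
\[N'(S)=\cofib\big(\one^{\Spec\kk[\phi^{\pm1}]}\to H(S)\big).\]
We have just seen that $N'(\{z_-\})=N'(\{z_\gamma\})=0$. For
$\gamma=h(r)\in\Sigma$, the set $D$ is the union of $q(B(a,r))$ and the closed
annulus
\[Y_\gamma=\{w\in D:w(\phi)<\gamma'\text{ for all }\gamma'>\gamma\text{ in }G\},\]
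and these meet in $\{z_\gamma\}$. By Lemma~\ref{lem:H}(3),
\[N(B)\simeq N'(Y_\gamma)\oplus N(B(a,r)).\]
By the minimality of $B$, the image of $\alpha$ in $N'(Y_\gamma)$ is nonzero for
every $\gamma\in\Sigma$.

If $\Sigma$ has no least element, then $\bigcap_\gamma Y_\gamma=\{z_-\}$. So
$\colim_\gamma N'(Y_\gamma)=0$, a contradiction.

Otherwise let $\gamma=h(r)$ be the least element of $\Sigma$, and use the notation
of Lemma~\ref{lem:circle} for the pair $(a,r)$. Then
$Y_\gamma=C\cup\{z_-,z_\gamma\}$, with $C$ open. The points $z_-$ and $z_\gamma$ are
the specializations of $\mu$ given by $\xi=\infty$ and $\xi=0$. For either of them,
$\Lambda(\{\mu,z\})\to\Lambda(\{\mu\})$ is an equivalence by
Lemma~\ref{lem:ordered}(3),(4). Comparing stalks, we get $H(Y_\gamma)\simeq H(C)$.
Proposition~\ref{prop:circle} now gives
\[N'(Y_\gamma)\simeq\bigoplus_yN(B_y).\]
Each $B_y$ is a ball strictly contained in $B$, so $\alpha$ vanishes in every
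summand. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
After a translation we may assume that $y$ is not the origin. Apply
Lemma~\ref{lem:circle} to the minimal pair $(0,0)$, for which $\kk=\gr L$ and
$\xi=T$. If $y$ is generic, then $Z_y=\{\mu\}$ and
$\gr(\mu)=\gr L\otimes_\kappa k(y)$. If $y$ is closed, then $Z_y=q(B_y)$ and
$\gr_{B_y}=\gr L\otimes_\kappa k(y)$, and Proposition~\ref{prop:ball} applies.
\end{proof}

\section{Nearby cycles}\label{sec:nearby}

In this section we prove that $c\colon\Phi\to j_*\one$ is an equivalence.

\begin{proposition}\label{prop:sbc}
For a smooth map $g\colon X\to Y$ in $\cS$, the map $g^*\Phi_Y\to\Phi_X$ is an
equivalence.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:stalk} the claim is local, so we may assume that $g$ is \'etale or
that $X=\Aff^1_Y$. As $Y'$ runs over the modifications of $Y$, the $X_{Y'}$ are
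modifications of $X$. By smooth base change in $\SH$, our map is the colimit of the
pushforwards of the maps $\cL_{Y'}|_{X_{Y'}}\to\Phi_{X_{Y'}}$. By
Lemma~\ref{lem:points}, we may check it at a point $x\in\lim X_{Y'}$. Let
$z\in\RZ(Y)$ be the image of $x$. We may assume that $t$ vanishes at $z$.

By Lemmas~\ref{lem:stalk} and~\ref{lem:ordered} and
Proposition~\ref{prop:valuative}, the map at $x$ is
\[\one^{\Spec(\gr L_z\otimes_{k(z)}k(x))}\simeq\cL_{\cO_z}|_{k(x)}\longrightarrow
\Phi_{\cO_x}|_{k(x)}\simeq H(S),\]
where $S\subset\Spa(\cO_x)$ is the set of valuations centered at $x$. The elements
of $J_z$ are infinitely divisible by $t$, so they have value $\infty$ on $S$. Thus
$S$ consists of valuations on $\cO_x/J_z\cO_x$ extending that of $W_z$.

If $g$ is \'etale, this quotient is a valuation ring with the same value group as
$W_z$ \cite[Tag 0ASJ]{Stacks}. So $S$ is a single point $w$, with
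$\gr(w)=\gr L_z\otimes k(x)$, and we are done.

If $X=\Aff^1_Y$, we may replace $W_z$ by its henselization. Indeed, a valued field
$F$ over $L_z$ has $L_z^h\subset F^h$. So each point of $S$ extends uniquely to
$L_z^h[T]$, with the same value group and residue field. This spectral bijection
respects coarsenings, so it is a homeomorphism, and the sheaves of leading terms
have the same stalks. Theorem~\ref{thm:disc} completes the proof.
\end{proof}

\begin{definition}
A \emph{rigid spectrum} $\cE$ is a collection of objects $\cE_X\in\SH(X)$, for
$X\in\cS$, with coherent maps $f^*\cE_Y\to\cE_X$ for $f\colon X\to Y$. We require
these maps to be equivalences for smooth $f$, and to induce equivalences
$\cE_Y\simeq f_*\cE_X$ for modifications $f$.
\end{definition}

Put $\cE^n(X)=\map(\one,\Sigma^{2n,n}\cE_X)$. By the definition of $\SH$, a rigid
spectrum is the same as a sequence of $\Aff^1$-invariant Nisnevich sheaves of
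spectra $\cE^n$ on $\cS$ which invert modifications, together with equivalences
$\cE^n\simeq\Omega_{\PP^1}\cE^{n+1}$. The objects $j_*\one$ form a rigid spectrum
$J$. By Proposition~\ref{prop:sbc} the $\Phi_X$ form one too, and $c$ is a map of
rigid spectra.

We extend each $\cE^n$ by limits to presheaves on $\cS$. For a separated
$\ZZ[t^{\pm1}]$-scheme $U$ of finite type, let $U^\an$ be the presheaf
$X\mapsto U(X[1/t])$. The functor $U\mapsto U^\an$ preserves finite limits. For
$Y\in\cS$ there is a map $Y\to Y[1/t]^\an$, and we abbreviate its target to $Y^\an$.

\begin{lemma}\label{lem:an}
Let $\cE$ be a rigid spectrum.
\begin{enumerate}
\item The presheaf $U\mapsto\cE^n(U^\an)$ is an $\Aff^1$-invariant Nisnevich sheaf.
\item Let $Y$ be $\PP^1$ or $\Gm$ over $\ZZ[t]$. For every presheaf $\mathcal G$,
the map $\cE^n(\mathcal G\times Y^\an)\to\cE^n(\mathcal G\times Y)$ is an
equivalence.
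\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau$ be the topology on $\cS$ generated by Nisnevich covers and modifications.
Both classes are stable under base change, and modifications are monomorphisms in
$\cS$. So $\cE^n$ is a $\tau$-sheaf.

For Nisnevich descent it is enough to show that, for $X\in\cS$, any Nisnevich cover
of $X[1/t]$ has a section $\tau$-locally on $X$. Let $z\in\RZ(X)$. We claim that
$\cO_z^h[1/t]$ is a henselian local ring. This is clear if $t$ is a unit at $z$.
Otherwise $J_z\cO_z^h$ is an ideal of $\cO_z^h[1/t]$ whose quotient is the field
$W_z^h[1/t]$. The pair is henselian, because this property depends only on the ideal
as a nonunital ring \cite[Tag 09XI]{Stacks}.

The cover therefore has a section over $\cO_z^h[1/t]$. It spreads out to
$X''[1/t]$, where $X''$ is a Nisnevich neighborhood of the image of $z$ in a
modification $X'$. The map $X''\to X'$ splits over a locally closed constructible
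subset containing that image. By compactness of the constructible topology, the
preimages of finitely many such subsets cover $\RZ(X)$. The corresponding $X''$ give
a Nisnevich cover of a common modification, as required.

Next, $\cE^n$ inverts $\mathcal G\times\Aff^1\to\mathcal G$ for every presheaf
$\mathcal G$. Multiplication $\Aff^1\times\Aff^{1,\an}\to\Aff^{1,\an}$ contracts
$\Aff^{1,\an}$, so $\cE^n$ also inverts $\mathcal G\times\Aff^{1,\an}\to\mathcal G$.
This proves (1).

The map $\PP^1\to\PP^{1,\an}$ is injective by separatedness. It is $\tau$-locally
surjective, as one sees by taking the closure of a graph. This gives (2) for
$\PP^1$. The case of $\Gm$ follows by comparing the Mayer--Vietoris squares of the
standard covers of $\PP^1$ and $\PP^{1,\an}$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $X\in\cS$, the map $c\colon\Phi_X\to j_*\one$ is an equivalence.
\end{theorem}

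\begin{proof}
We first construct a section of $c$. By Lemma~\ref{lem:an}, the presheaves
$U\mapsto\Phi^n(U^\an)$ are $\Aff^1$-invariant Nisnevich sheaves, and each is the
$\PP^1$-loop object of the next. So they define motivic spectra
$\Phi^\an_U\in\SH(U)$, contravariant in $U$. For $U=\Spec\ZZ[t^{\pm1}]$ the presheaf
$U^\an$ is final. The unit of $\Phi$ thus gives compatible maps
$\one_U\to\Phi^\an_U$ for all $U$. The composites
\[J^n(X)=(\Sigma^{2n,n}\one)(X[1/t])\longrightarrow\Phi^n(X^\an)\longrightarrow
\Phi^n(X)\]
define a map of rigid spectra $\sigma\colon J\to\Phi$ which preserves the unit. By
adjunction, an endomorphism of $j_*\one$ is determined by its value on the unit. So
$c\sigma$ is an equivalence, and $\Phi\simeq J\oplus\cE$ with $\cE=\cofib(\sigma)$.
We must show that $\cE=0$.

Let $f=(f_1,\dots,f_r)$ be a tuple of units on $X[1/t]$. Each $f_k$ is a homogeneous
unit of the algebra $R^\circ$ of Example~\ref{ex:can}, of degree the fractional ideal
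$(f_k)$. We obtain a map $\Spec_XR^\circ\to\mathbb{G}^r_{m,X}$, and hence a
\emph{symbol map}
\[\ell_f\colon\one^{\Gm^r}\to\cL_X\to\Phi_X.\]
We claim that its projection to $\cE_X$ is null.

The construction is functorial in $(X,f)$. The projections therefore form a single
class in $\pi_0\cE'((\Gm^r)^\an)$, where $\cE'(X)=\map(\one^{\Gm^r},\cE_X)$. This
presheaf is a finite sum of shifts of the $\cE^n$. By Lemma~\ref{lem:an}(2), it
suffices to show that the class vanishes on the object $\Gm^r$ of $\cS$. There the
$f_k$ are units on $X$ itself, so $\ell_f$ factors through the unit
$\one\to\Phi_X$. The unit factors through $\sigma$, which proves the claim.

Now let $z\in\RZ(X)$, and write $\Phi_z$ and $\cE_z$ for the colimits over $X'$ of
$\Phi_{X'}|_{k(z)}$ and $\cE_{X'}|_{k(z)}$. If $t$ is a unit at $z$, then $\cE_z=0$.
Otherwise $\Phi_z=\one^{\Spec\gr L_z}$ by Lemmas~\ref{lem:stalk}
and~\ref{lem:ordered}. This is a filtered colimit over the finitely generated
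subgroups of the value group. Lift a basis of such a subgroup to a tuple $f$ in
$\cO_z[1/t]^\times$, and spread $f$ out to an open subscheme of a modification. The
map from the corresponding term of the colimit to $\Phi_z$ is then $\ell_f$.

Thus every map from a compact object to $\Phi_z$ factors through a symbol map, and so
becomes null in $\cE_z$. As $\Phi_z\to\cE_z$ has a section, $\cE_z=0$. By
Lemma~\ref{lem:points}, $\cE_X=\colim\pi_*\cE_{X'}=0$.
\end{proof}

\begin{corollary}\label{cor:main}
For every ring $A$ and $t\in A$ we have $i^*j_*\one\simeq H(\Spa(A))$. If $t$ is a
nonzerodivisor, then $j_*\one\simeq\Phi_A$.
\end{corollary}

\begin{proof}
The second claim follows from Theorem~\ref{thm:main} by continuity. Both sides of the
first are pushed forward from the quotient of $A$ by its $t$-power torsion, and for
that quotient we apply Proposition~\ref{prop:valuative} with $I=(t)$.
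\end{proof}

\section{Applications}

We now deduce Theorems~\ref{thm:introval} and~\ref{thm:introtilt}.

\subsection{Valuation rings}

\begin{theorem}\label{thm:val}
Let $V$ be a valuation ring and let $t\in V$ be nonzero. Then $\cL_V\to j_*\one$ is an
equivalence, where $j\colon\Spec V[1/t]\to\Spec V$. Consequently
Theorem~\ref{thm:introval}(1) holds.
\end{theorem}

\begin{proof}
Write $V$ as the union of its finitely generated $\ZZ[t]$-subalgebras $A_\lambda$. By
the valuative criterion, each modification of $\Spec A_\lambda$ is dominated by
$\Spec V$, and hence by some $\Spec A_{\lambda'}$. By cofinality,
\[\Phi_V=\colim\cL_{A_\lambda}|_V=\cL_V,\]
and Corollary~\ref{cor:main} gives the first claim.

The canonical log structure of $V$ is ordered by the convex subgroup generated by
$v(t)$. We restrict to $\kappa$ using Lemma~\ref{lem:ordered}(1),(2), and take the
colimit over $t$. This shows that the pushforward of $\one$ from $L$ restricts to
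$\one^{\Spec\gr L}$. In rank one we have $L=V[1/t]$ and $\kappa=(V/t)_{\mathrm{red}}$
for any nonzero nonunit $t$, and the cartesian square is \eqref{eq:support}.
\end{proof}

\begin{corollary}\label{cor:pdiv}
Suppose moreover that the value group of $V$ is $p$-divisible and that $p$ is
nilpotent in $V/t$. Then $E(X\text{ on }t)/p=0$ for every lisse $E\in\SH(V)$ and
every smooth $V$-scheme $X$. In particular Theorem~\ref{thm:introval}(2) holds.
\end{corollary}

\begin{proof}
It is enough to show that $\cofib(\one\to\cL_V)/p=0$. By
Lemma~\ref{lem:ordered}(1), $\cL_V$ is a filtered colimit of algebras
$\cL(f_1,\dots,f_r)$. Given $n=p^m$, we may rescale the $f_k$ by units so that
$f_k=g_k^n$. The map to $\cL_V$ then factors through $\cL(g_1,\dots,g_r)$.

The cofiber sequence of Example~\ref{ex:snc} gives the cofiber of
$\one\to\cL(f_1,\dots,f_r)$ a filtration with $r$ steps. It is supported on
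$(V/t)_{\mathrm{red}}$, which is an $\FF_p$-algebra. The $n$th power map of $\Gm$
acts on the summand $\Sigma^{-1,-1}\one$ of $\one^{\Gm}$ by
\[n_\epsilon=\sum_{k=0}^{n-1}\langle(-1)^k\rangle=(p_\epsilon)^m\in\mathrm{GW}(\FF_p)\]
\cite[Lem.~3.14]{Mor}. So the transition map acts on each graded piece by a positive
power of $n_\epsilon$.

Now $p_\epsilon-p$ is nilpotent in $\mathrm{GW}(\FF_p)$, and $p^2$ acts by zero on any
object of the form $M/p$. For large $m$, the transition map is therefore null modulo
$p$ on the graded pieces. A composite of $r$ such maps is null, so the colimit
vanishes modulo $p$.

For Theorem~\ref{thm:introval}(2), take $t=p$ in mixed characteristic, and pass to the
colimit over $t$ in characteristic $p$.
\end{proof}

\begin{remark}[The Hopkins--Morel isomorphism]\label{rem:HM}
For $V=\ZZ_{(p)}$, Theorem~\ref{thm:val} says that
$i^*j_*\one\simeq\one\oplus\Sigma^{-1,-1}\one$. This gives another proof of the theorem
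of Bachmann--Hopkins \cite[Thm.~7.2]{BHop} that
\[\theta\colon M=\MGL/(a_1,a_2,\dots)\to H\ZZ\]
is an equivalence over $\FF_p$. Indeed, Spitzweck \cite{Spi} constructs $H\ZZ$ and
$\theta$ over $\ZZ$, compatibly with their classical versions over fields, and
$j^*\theta$ is an equivalence by the theorem of Hopkins--Morel--Hoyois \cite{Hoy15}.
As $M$ is cellular, the map $i^*M\to i^*j_*j^*M=i^*M\otimes i^*j_*\one$ is split
injective. It factors as
\[i^*M\to i^*H\ZZ\to i^*j_*j^*H\ZZ\simeq i^*j_*j^*M,\]
so $i^*\theta$ has a retraction $\beta$. The endomorphism $i^*\theta\circ\beta$ of
$H\ZZ_{\FF_p}$ fixes the unit. Since $H\ZZ_{\FF_p}$ is the zero slice of the sphere
\cite{Lev}, it is the identity.
\end{remark}

\subsection{Perfectoid rings}

Let $A$ be a perfectoid ring in the sense of \cite[Def.~3.5]{BMS}. By
\cite[Lem.~3.9]{BMS}, there is $\varpi^\flat\in A^\flat$ such that
$\varpi=(\varpi^\flat)^\sharp$ is a unit multiple of $p$. The multiplicative map
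$\sharp$ induces a ring isomorphism $A^\flat/\varpi^\flat\cong A/\varpi$, and
$A[1/\varpi]$ is a perfectoid Tate ring (possibly zero) with tilt
$A^\flat[1/\varpi^\flat]$; see \cite[Lem.~3.21]{BMS} and \cite[\S2.1]{CS}.

We use the following form of the tilting correspondence (\cite[Thm.~6.3]{Sch},
\cite[Thm.~3.6.14]{KL}). The rule $w\mapsto w^\flat=w\circ\sharp$ is a homeomorphism
$\Spa(A)\cong\Spa(A^\flat)$. If $(K,K^+)$ is the completed valued field at $w$, then
the one at $w^\flat$ is its tilt $(K^\flat,K^{\flat+})$.

\begin{theorem}\label{thm:tilt}
The nearby cycles $i^*j_*\one$ of $(A,\varpi)$ and of $(A^\flat,\varpi^\flat)$ are
naturally equivalent as commutative algebras in $\SH(A/\varpi)$. Consequently
Theorem~\ref{thm:introtilt} holds.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:main} and Lemma~\ref{lem:H}(1), it suffices to identify the two
sheaves of leading terms on $\Spa(A)=\Spa(A^\flat)$, together with their submonoids
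and augmentations.

Let $U$ be a quasi-compact open, and decorate the rings of Construction~\ref{con:H}
for $A^\flat$ with a $\flat$. The map $\sharp$ extends to a multiplicative map
$\cO^\flat(U)\to\cO(U)$ which preserves values at every point. So for
$\gamma\in\cO^\flat(U)^\times$ it sends $\gamma A^\flat_U$ to $\gamma^\sharp A_U$. The
map $\sharp\colon K^{\flat+}\to K^+$ is additive modulo $p$. Hence, for
$f,g\in\gamma A^\flat_U$ and $w\in U$,
\[w\big((f+g)^\sharp-f^\sharp-g^\sharp\big)\geq w(p)+w(\gamma^\sharp)>w(\gamma^\sharp).\]
Thus $\sharp$ induces a map of graded $A/\varpi$-algebras $\gr^\flat(U)\to\gr(U)$,
compatible with the submonoids and augmentations.

Leading terms do not change under completion. So the stalk of this map at $w$ is
\[\bigoplus_{\gamma}\gamma K^{\flat+}/\gamma K^{\flat\circ\circ}\longrightarrow
\bigoplus_{\gamma}\gamma K^{+}/\gamma K^{\circ\circ},\]
where $K^{\circ\circ}$ is the ideal of topologically nilpotent elements, and the sums
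run over the value groups. It is an isomorphism, because $\sharp$ identifies the value
groups and $K^{\flat+}/\varpi^\flat\cong K^+/\varpi$.

For the last claim, a lisse $E\in\SH(\ZZ)$ has the same restriction to
$A/\varpi=A^\flat/\varpi^\flat$ from either side. We conclude by \eqref{eq:support}.
\end{proof}

\begin{question}
Theorem~\ref{thm:tilt} concerns smooth schemes over $A$, that is, rigid spaces of good
reduction. Let $K$ be a perfectoid field. Are the full categories of rigid analytic
motivic spectra over $K$ and $K^\flat$ equivalent, for the Nisnevich topology and with
integral coefficients? Our method does not decide this. With rational coefficients and
\'etale descent it is the theorem of Vezzani \cite{Vez}.
\end{question}

\end{document}
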